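# Exact planar emulators and distance-preserving minors need Θ(k⁴) vertices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct unweighted planar graphs with $k$ terminals such that every edge-weighted planar graph with the same terminal distances has $\Omega(k^4)$ vertices. The best previous lower bound was $\Omega(k^2)$. Our bound matches the upper bound of Krauthgamer, Nguyen and Zondiner. It therefore determines, up to a constant factor, the worst-case size of exact planar emulators and of distance-preserving minors. For terminals on $f$ faces we obtain the tight bound $\Omega(f^2k^2)$. The proof chains together $\Theta(k^2)$ repelling pairs in the sense of Chen, Pylyavskyy and Tan. The chain comes from a new arrangement of $n$ pseudolines with a monotone path that makes $\Omega(n^2)$ turns.

## 1. Introduction

Let $G$ be an undirected graph with nonnegative edge lengths and a set $T$ of $k$ terminals. An *exact planar emulator* of $(G,T)$ is a planar graph $H$ with nonnegative edge lengths and $T\subseteq V(H)$, such that $d_H=d_G$ on $T$. A *distance-preserving minor* is a minor of $G$, with freely chosen nonnegative edge lengths, that retains the terminals and their distances. Size means number of vertices.

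### Previous results

- Krauthgamer, Nguyen and Zondiner [KNZ14] proved that every graph has a distance-preserving minor of size $O(k^4)$, and that some planar graphs require $\Omega(k^2)$. They left the gap open.
- The best bounds for exact planar emulators of planar graphs were also $O(k^4)$ and $\Omega(k^2)$ [KNZ14, CO20]. If the terminals lie on one face, the answer is $\Theta(k^2)$ [CO20, GHP20].
- Li, Tan and Zhang [LTZ25] constructed exact planar emulators of size $O(f^2k^2)$ when the terminals lie on $f$ faces. They asked whether $O(k^2)$ always suffices.
- With distortion $1+\varepsilon$, planar emulators of size $\tilde O(k/\varepsilon^{O(1)})$ exist [CKT22]. The known lower bound, stated for minors, was $\Omega(k/\varepsilon)$; see [KNZ14] and [CKT22, Table 1].

### New results

**Theorem 1.** For every $k$ there is an unweighted planar graph $G$ with $k$ terminals, at pairwise distances $O(k^2)$, with the following property. Every edge-weighted planar graph $H$ satisfying $|d_H-d_G|<\frac12$ on all terminal pairs has $\Omega(k^4)$ vertices.

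Nothing is assumed about the embedding of $H$. Minors of planar graphs are planar, so the worst-case size of a distance-preserving minor is $\Theta(k^4)$, both for general graphs and for planar graphs. The worst-case size of an exact planar emulator is also $\Theta(k^4)$, which answers the question of [LTZ25] negatively. In fact their upper bound is tight for every $f$.

**Theorem 2.** For all $1\le f\le k$ there is a plane graph with $k$ terminals, covered by at most $f$ faces, all of whose exact planar emulators have $\Omega(f^2k^2)$ vertices.

**Theorem 3.** For all $k$ and $0<\varepsilon\le1$ there is a planar graph $G$ with $k$ terminals such that every planar $H$ satisfying $d_G\le d_H\le(1+\varepsilon)d_G$ on terminal pairs has $\Omega(\min\{k^4,\ k/\varepsilon^{3/2}\})$ vertices.

To avoid losing logarithmic factors, we also settle a problem in discrete geometry.

**Theorem 4.** There are arrangements of $n$ $x$-monotone pseudolines containing an $x$-monotone path with $\Omega(n^2)$ turns.

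This is optimal up to the constant, and it improves Matoušek's bound $\Omega(n^2/\log n)$ [Mat91]. For straight lines, Balogh et al. [BRSSS04] obtained $n^{2-O(1/\sqrt{\log n})}$.

### Method

Chen, Pylyavskyy and Tan [CPT26] say that two terminal pairs *repel* if re-pairing their endpoints increases the sum of the two distances. Shortest paths for repelling pairs are disjoint in every realization of the metric. They use pairwise repelling families to determine minimum realizations with all terminals on one face.

A pairwise repelling family has at most $k$ members, so crossing two such families forces only $O(k^2)$ vertices. We instead use a sequence of $\Theta(k^2)$ pairs in which only *consecutive* members need to repel. Further repelling pairs force the corresponding paths to meet every path of a second such sequence in a prescribed strict order. This gives $\Theta(k^4)$ distinct intersections.

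Section 2 constructs the pseudolines. Sections 3 and 4 turn them into a graph. Section 5 proves the lower bound, and Section 6 chooses the parameters.

The only external result needed for Theorem 1 is the planar case of the van Kampen–Flores theorem [Mat03, Chapter 5]:

> **(VKF)** For every continuous map of $K_5$ into the plane, the images of some two vertex-disjoint edges intersect.

## 2. A zigzag of quadratic length

Consider a word whose letters are nonzero integers. Each occurrence of a letter is a *wire*, and the letter is its *slope*. A wire is positive or negative according to its slope. The word lists the wires from bottom to top.

A *move* replaces two adjacent letters $cd$ by $dc$, and is allowed only if $c>d$. A *schedule* is a sequence of moves. We draw a schedule as a wiring diagram: each wire is the graph of a continuous function, and the $t$-th move is a crossing at abscissa $t$. The drawing has the following property.

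> **(W)** Two wires meet at most once. If they meet, their slopes differ, and the one with larger slope passes from below to above. Distinct crossings have distinct abscissae.

Write $\tau(w,w')$ for the abscissa at which $w$ and $w'$ cross. A *zigzag of length $\ell$* is a sequence of wires $w_0,\dots,w_\ell$, with repetitions allowed, such that signs alternate, consecutive wires cross, and
$$\tau(w_0,w_1)<\tau(w_1,w_2)<\dots<\tau(w_{\ell-1},w_\ell).$$

**Proposition 5.** For all large $n$, some schedule on at most $n$ wires has a zigzag of length $\Omega(n^2)$.

As in earlier constructions [Mat91, BRSSS04], we repeatedly add steeper wires that allow the path to reuse old ones. The following recursion loses only a constant factor over all its levels.

A *tile of type $(p,q,\ell)$* consists of words $U,V$ of lengths $p,q$, a schedule transforming $UV$ into $VU$, and a zigzag of length $\ell\ge2$ such that:

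- its first positive wire starts in block $U$, and its first negative wire starts in block $V$, of the initial word;
- its last positive wire ends in block $U$, and its last negative wire ends in block $V$, of the final word.

Only the words have to match. An individual wire may start in $U$ and end in $V$, and both words may contain letters of both signs.

**Lemma 6.** If there is a tile of type $(p,q,\ell)$, then for every integer $r\ge1$ there is a tile of type $(p+rq,\ p+r,\ \ell')$ with $\ell'\ge r\ell$.

*Proof.* Let $c$ be a positive letter larger than all those in use. Put $U'=c^rU$ and $V'=V^rU$. Starting from $U'V'$, perform rounds $j=1,\dots,r$:
$$
\begin{aligned}
c^{r-j+1}\,V^{j-1}(UV)V^{r-j}\,c^{j-1}U
&\ \longrightarrow\ c^{r-j+1}\,V^{j-1}(VU)V^{r-j}\,c^{j-1}U\\
&\ \longrightarrow\ c^{r-j}\,V^{j}\,U\,V^{r-j}\,c^{j}U .
\end{aligned}
$$
The first arrow runs the given schedule. The second moves one wire of slope $c$, called $c_j$, upward through $V^jUV^{r-j}$. The final word is $V^rUc^rU=V'U'$.

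Take the zigzag of the $j$-th run. Delete its last term if that term is positive. If $j>1$, also delete its first term if that term is positive. Call the resulting nonempty sequence $Z_j$.

When $c_j$ starts to move, the last wire of $Z_j$ is in the $j$-th block $V$. For $j<r$, the first wire of $Z_{j+1}$ is then in the $(j+1)$-st block $V$. So $c_j$ crosses these two wires in that order, after run $j$ and before run $j+1$. Hence
$$Z_1,c_1,Z_2,c_2,\dots,Z_r,c_r$$
is a zigzag. It has at least $\ell+(r-1)(\ell-1)+r=r\ell+1$ terms.

Its first two wires are those of the first run, so the positive one starts in $U'$ and the negative one starts in $V'$. Its last negative wire ends in the $r$-th block $V$, which is part of $V'$. Its last positive wire $c_r$ ends in $U'$. We thus have a tile of type $(p+r,p+rq,\ell')$.

Finally, turn the diagram upside down and negate all slopes. This preserves the allowed moves and the tile conditions, and it exchanges the first two parameters. ∎

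*Proof of Proposition 5.* The words $U=(1,1)$ and $V=(-1)$ give a tile of type $(p_0,q_0,\ell_0)=(2,1,2)$. Apply Lemma 6 repeatedly, with $r_i=\lceil p_i/\sqrt{q_i}\,\rceil\le p_i$. By induction,
$$2^i\le q_i\le p_i,\qquad 2p_i\le p_{i+1}\le2p_iq_i .$$
At step $i$, the ratio $p_iq_i/\ell_i$ is multiplied by at most
$$\Big(1+\frac{p_i}{r_iq_i}\Big)\Big(1+\frac{r_i}{p_i}\Big)\le\big(1+2q_i^{-1/2}\big)^2\le\big(1+2\cdot2^{-i/2}\big)^2 .$$
The product of these factors converges. So $p_iq_i\le C\ell_i$ for an absolute constant $C$.

Given an integer $N\ge2$, choose $i$ with $p_i\le N<p_{i+1}$. Apply Lemma 6 to the $i$-th tile with $r=\lceil N/q_i\rceil\le2p_i$. The two word lengths become at most $3N$ and $3p_i$. Apply it again with $r=\lceil N/p_i\rceil\le 2N/p_i\le N$. They become at most $9N$ and $4N$.

The resulting schedule has at most $13N$ wires and a zigzag of length at least $N^2\ell_i/(p_iq_i)\ge N^2/C$. Take $N=\lfloor n/13\rfloor$. ∎

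*Proof of Theorem 4.* Add idle wires to reach $n$. Extend the diagram to the right, ignoring slopes, by swapping adjacent wires that have not yet crossed until the initial order is reversed. Every two wires now cross exactly once. The zigzag traces a monotone path that turns at each of its $\Omega(n^2)$ crossings. ∎

## 3. From wires to sets and planar graphs

Fix a large $n$ and an integer $s\ge2$. By Proposition 5 there is a zigzag
$$b_1,a_1,b_2,a_2,\dots,b_L,a_L,\qquad L=\Theta(n^2),$$
on at most $n$ wires, with each $a_i$ positive and each $b_i$ negative. Discard the wires that do not occur in it. Put $\tau_i=\tau(a_i,b_i)$ and $\tau_i'=\tau(a_i,b_{i+1})$, so that $\tau_i<\tau_i'<\tau_{i+1}$.

### 3.1 The sets

Order $\Omega=\{1,\dots,L\}\times\{1,\dots,s\}$ lexicographically, and put $M=|\Omega|=sL$. For $0\le t\le M$, let $X_t$ consist of the first $t$ elements.

Place the element $(i,j)$ at the crossing point of $a_i$ and $b_i$. No other wire contains this point. For a wire $w$, define
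$$
\rho_w(i,j)=\begin{cases}
j&\text{if } w\in\{a_i,b_i\},\\
0&\text{if $w$ is positive and the point is above $w$},\\
0&\text{if $w$ is negative and the point is below $w$},\\
s+1&\text{otherwise.}
\end{cases}
$$
For $0\le u\le s$, introduce a symbol $w^u$ with *label*
$$\lambda(w^u)=\{\xi\in\Omega:\rho_w(\xi)\le u\}.$$
These symbols will become terminals. For $1\le u\le s$, put
$$\Gamma_w^u=\lambda(w^u)\setminus\lambda(w^{u-1})=\{(i,u):w\in\{a_i,b_i\}\}.$$

**Lemma 7.** Suppose a positive wire $a$ crosses a negative wire $b$. For all $u,v$ there is a $t$ with
$$|\lambda(a^u)\triangle X_t|+|X_t\triangle\lambda(b^v)|=|\lambda(a^u)\triangle\lambda(b^v)|.$$

*Proof.* It suffices that $X_t$ contain the intersection of the two labels and be contained in their union.

To the left of the crossing, $a$ is below $b$. Every element there is above $a$ or below $b$, so it belongs to the union. Every element to the right of the crossing is below $a$ or above $b$, so it does not belong to the intersection.

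Let $X_t$ consist of the elements to the left and, if $\tau(a,b)=\tau_i$ for some $i$, also the elements $(i,j)$ with $j\le\min(u,v)$. ∎

We now define a sequence of pairs of symbols, called *trunks*. For $i=1,\dots,L$ in turn, list
$$(a_i^1,b_i^1),\ (a_i^2,b_i^2),\ \dots,\ (a_i^{s-1},b_i^{s-1}),\ (a_i^s,b_{i+1}^0),$$
omitting the last pair when $i=L$. There are $m=M-1$ trunks.

**Lemma 8.** Any two consecutive trunks can be written, in order, as $\{w^{u-1},y\}$ and $\{w^u,y'\}$, where
$$|\lambda(y)\cap\Gamma_w^u|<|\lambda(y')\cap\Gamma_w^u|.$$

*Proof.* Suppose a wire $g$ of the opposite sign crosses $w$. By the definition of $\rho_g$, an element $(i,u)\in\Gamma_w^u$ belongs to $\lambda(g^v)$ exactly when
$$(\tau_i,u)\le(\tau(w,g),v)$$
lexicographically. Call the right side the *threshold* of $g^v$. There are three kinds of consecutive trunks:

| $w$ | $u$ | $y$ | $y'$ | threshold of $y$ | threshold of $y'$ | element gained |
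|---|---|---|---|---|---|---|
| $a_i$ | $2,\dots,s-1$ | $b_i^{u-1}$ | $b_i^u$ | $(\tau_i,u-1)$ | $(\tau_i,u)$ | $(i,u)$ |
| $a_i$ | $s$ | $b_i^{s-1}$ | $b_{i+1}^0$ | $(\tau_i,s-1)$ | $(\tau'_i,0)$ | $(i,s)$ |
| $b_{i+1}$ | $1$ | $a_i^s$ | $a_{i+1}^1$ | $(\tau'_i,s)$ | $(\tau_{i+1},1)$ | $(i+1,1)$ |

In each row the threshold increases, so no element of $\Gamma_w^u$ is lost. The listed element is gained. ∎

### 3.2 The caps

The next construction is a variant of the rhombic tilings associated with strongly separated set systems [LZ98].

**Lemma 9.** For each of the two signs there is an unweighted plane graph $C$, called a *cap*, with labels $\lambda:V(C)\to2^\Omega$, such that:

1. Labels of adjacent vertices differ in exactly one element.
2. $C$ is drawn in a half-strip whose short side is a path $x_0,\dots,x_M$, the *base*, with $\lambda(x_t)=X_t$.
3. $d_C(v,x_t)=|\lambda(v)\triangle X_t|$ for all $v$ and $t$.
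4. For every wire $w$ of the given sign, some bounded face contains vertices $w^0,\dots,w^s$ with the labels defined above.

*Proof.* We maintain an ordering $\pi$ of $\Omega$ and an $x_0$–$x_M$ path, the *front*, whose labels are the successive initial segments of $\pi$. Everything drawn so far lies between the base and the front. Initially $\pi$ is increasing and the front is the base.

**The operation.** Choose a block $I$ of at least two consecutive elements of $\pi$, and let $Y$ be the set of elements preceding it. Rearrange $I$ in decreasing order. On the free side of the front, draw a new path of length $|I|$ between the front vertices labelled $Y$ and $Y\cup I$. Label it by the new initial segments, and reroute the front through it.

This preserves (1) and (2). By (1), the inequality $\ge$ in (3) always holds. For the reverse inequality, consider a new vertex. Its label is $Y\cup J$, where $J$ consists of the largest $|J|$ elements of $I$. The set $X_t\cap I$ consists of the smallest $|X_t\cap I|$ elements of $I$. So either $J\cap X_t=\emptyset$ or $I\setminus J\subseteq X_t$.

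In the first case, walk along the new path to $Y$. In the second, walk to $Y\cup I$. Each step reduces the symmetric difference with $X_t$ by one, and the walk ends at an old vertex. Thus (3) is preserved.

**Processing the wires.** Process the wires of the given sign in order of nonincreasing absolute slope. For a wire $w$, do the following.

- (a) While some $\xi$ immediately precedes some $\eta$ with $\rho_w(\xi)>\rho_w(\eta)$, swap them by applying the operation to $\{\xi,\eta\}$.
- (b) Apply the operation to the block $\{\xi:1\le\rho_w(\xi)\le s\}$, which has at least $s$ elements.

After (a), the order $\pi$ is sorted by $\rho_w$, so $\lambda(w^0),\dots,\lambda(w^s)$ occur on the front. Step (b) creates a bounded face containing these vertices. Later operations leave that face intact. This gives (4).

It remains to check that the operation really performs each swap in (a), that is, that $\xi<\eta$. Suppose instead that $\eta<\xi$. Then an earlier operation moved $\xi$ ahead of $\eta$. It was not a swap for $w$, so it belonged to an earlier wire $g$. Whether it was of kind (a) or (b), we have
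$$\rho_g(\eta)\ge1,\qquad\rho_g(\xi)\le s .$$
The inequality $\rho_w(\xi)>\rho_w(\eta)$ gives
$$\rho_w(\eta)\le s,\qquad\rho_w(\xi)\ge1 .$$

Suppose the wires are positive. Then $\eta$ is weakly below $g$ and weakly above $w$, while $\xi$ is weakly above $g$ and weakly below $w$. No element lies on two positive wires. So $w$ is strictly below $g$ at the abscissa of $\eta$, and strictly above $g$ at that of $\xi$. Since $\eta<\xi$, property (W) implies that $w$ has larger slope than $g$. This contradicts the processing order. For negative wires, turn the diagram upside down and negate the slopes. ∎

Symbols belonging to different wires may name the same vertex. This does not affect any argument below.

## 4. The hard instance

### 4.1 Construction

Start with the plus-shaped unit grid on the integer points of
$$\big([-2M,3M]\times[0,M]\big)\ \cup\ \big([0,M]\times[-2M,3M]\big).$$
Glue four caps to the ends of its arms, each drawn pointing outward:

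| cap | sign | base vertex $x_t$ is identified with |
|---|---|---|
| west, $\mathsf W$ | positive | $(-2M,t)$ |
| east, $\mathsf E$ | negative | $(3M,t)$ |
| south, $\mathsf S$ | positive | $(t,-2M)$ |
| north, $\mathsf N$ | negative | $(t,3M)$ |

Call the result the *core*. For each cap $C$, add two *anchors* $z_C^-$ and $z_C^+$. Join them to its vertices $x_0$ and $x_M$, respectively, by paths of length $10M$. Set $\lambda(z_C^-)=\emptyset$ and $\lambda(z_C^+)=\Omega$. The anchors surround the core in the cyclic order
$$z_{\mathsf W}^-,\ z_{\mathsf W}^+,\ z_{\mathsf N}^-,\ z_{\mathsf N}^+,\ z_{\mathsf E}^+,\ z_{\mathsf E}^-,\ z_{\mathsf S}^+,\ z_{\mathsf S}^- .$$
Add a wheel with this rim and with a hub $o$ drawn outside. Realize each wheel edge by a path of length $10M$. (A wheel is also used to constrain planar realizations in [DKK+26].)

This defines an unweighted plane graph $G$. Its terminals are the hub, the eight anchors, and the vertices $w^u$ of the four caps. We call the vertices $w^u$ *inner terminals*. There are at most $2n(s+1)+9$ terminals. They are covered by at most $2n+4$ faces: two for each wire, and four triangles of the wheel.

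Reflection in the line $y=x$ gives an automorphism of $G$ that exchanges $\mathsf W$ with $\mathsf S$ and $\mathsf E$ with $\mathsf N$.

The sequence of Section 3.1 gives $m$ *horizontal trunks* between $\mathsf W$ and $\mathsf E$, and $m$ *vertical trunks* between $\mathsf S$ and $\mathsf N$. A *leash* is a pair consisting of an inner terminal and an anchor of the same cap.

### 4.2 Distances

Write $D=d_G$.

**Lemma 10.** All terminal distances are at most $21M$, and the following hold.

1. Distinct wheel vertices are at distance $10M$ if they are adjacent in the wheel, and at least $20M$ otherwise. The hub is at distance at least $20M$ from every inner terminal.
2. An inner terminal is at distance at least $4M$ from the inner terminals of other caps, and at least $14M$ from their anchors.
3. Every leash $\{t,z\}$ satisfies $D(t,z)=10M+|\lambda(t)\triangle\lambda(z)|\le11M$.
4. Inner terminals $t,t'$ of opposite caps satisfy $D(t,t')\ge5M+|\lambda(t)\triangle\lambda(t')|$. Equality holds for trunks, whose distances are therefore at most $6M$.

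*Proof.* Every cap vertex is within distance $M$ of each vertex of its base. In the grid, vertices of different bases are at distance between $4M$ and $6M$. So in the core, any two cap vertices are at distance at most $8M$, and at least $4M$ if their caps differ.

Leaving the core and returning costs at least $20M$, so these distances are the same in $G$. Similarly, a shortest path from an anchor to a cap vertex enters the core along that anchor's own path: this costs at most $18M$, while any other route costs at least $20M$. Together with Lemma 9(3), these observations give (1)–(3) and the bound $21M$.

For (4), by symmetry consider $\mathsf W$ and $\mathsf E$. Map the core to $2^\Omega\times\mathbb Z$ as follows. A grid vertex $(x,y)$ goes to $(X_{\bar y},x)$, where $\bar y$ is the point of $[0,M]$ nearest to $y$. A vertex $v$ of $\mathsf W,\mathsf E,\mathsf S,\mathsf N$ goes, respectively, to
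$$(\lambda(v),-2M),\quad(\lambda(v),3M),\quad(\emptyset,|\lambda(v)|),\quad(\Omega,|\lambda(v)|).$$
The definitions agree on the bases. Along each edge, the image moves by at most one in the metric $|A\triangle A'|+|x-x'|$. This proves the inequality.

For a trunk, choose the index given by Lemma 7 and cross the grid along that row. By Lemma 9(3), this route attains equality. ∎

### 4.3 Repelling pairs

We use repulsion with a margin. Two terminal pairs *repel* if they can be written as $\{t_1,t_2\}$ and $\{t_3,t_4\}$ so that
$$D(t_1,t_2)+D(t_3,t_4)+2\le D(t_1,t_3)+D(t_2,t_4).$$

**Lemma 11.**

- **(R1)** Vertex-disjoint wheel edges repel.
- **(R2)** A spoke $\{o,z\}$ repels every trunk, and every leash not containing $z$.
- **(R3)** Leashes of different caps repel. Leashes of $\mathsf W$ and $\mathsf E$ repel all vertical trunks. Leashes of $\mathsf S$ and $\mathsf N$ repel all horizontal trunks.
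- **(R4)** Write two consecutive horizontal or vertical trunks as in Lemma 8, and let $z^\pm$ be the anchors of the cap containing $w^{u-1}$ and $w^u$. Then each of $\{w^{u-1},y\}$ and $\{w^{u-1},z^-\}$ repels each of $\{w^u,y'\}$ and $\{w^u,z^+\}$.

*Proof.* Lemma 10 gives the following bounds, which prove (R1)–(R3) because $M\ge2$.

| pairs | sum at most | re-paired sum at least |
|---|---|---|
| disjoint wheel edges | $20M$ | $20M+10M$ |
| spoke and trunk or leash | $21M$ | $20M+10M$ |
| leashes of different caps | $22M$ | $14M+14M$ |
| leash and perpendicular trunk | $17M$ | $14M+4M$ |

In the first row, the wheel has no $K_4$ subgraph, so some re-pairing contains a nonadjacent pair. In the second, pair the hub with an inner terminal. In the third, exchange the anchors. In the fourth, either re-pairing works.

For (R4), put $\Gamma=\Gamma_w^u$ and $\theta(e)=|\lambda(e)\cap\Gamma|$. Let $e\in\{y,z^-\}$ and $e'\in\{y',z^+\}$. Since $\theta(z^-)=0$ and $\theta(z^+)=|\Gamma|$, Lemma 8 gives $\theta(e)<\theta(e')$. For every $A\subseteq\Omega$,
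$$|\lambda(w^u)\triangle A|-|\lambda(w^{u-1})\triangle A|=|\Gamma|-2|A\cap\Gamma|.$$
The pairs $\{w^{u-1},e\}$ and $\{w^u,e'\}$ are trunks or leashes, so Lemma 10(3,4) gives their distances exactly. It also bounds the re-paired distances from below. Hence
$$
\begin{aligned}
D(w^u,e)-D(w^{u-1},e)&\ge|\Gamma|-2\theta(e),\\
D(w^{u-1},e')-D(w^u,e')&\ge2\theta(e')-|\Gamma|.
\end{aligned}
$$
The right sides sum to at least $2$. ∎

## 5. Every planar emulator is large

**Proposition 12.** Let $H$ be a planar graph with nonnegative edge lengths that contains the terminals of $G$ and satisfies $|d_H-D|<\frac12$ on all terminal pairs. Then at least $(M-1)^2$ vertices of $H$ lie on shortest paths between these terminals.

Fix any plane drawing of $H$. Break ties between shortest paths by a sufficiently small generic positive perturbation of the edge lengths. Each terminal pair then has a designated path that is shortest for the original lengths. Any two designated paths are disjoint or intersect in a common subpath, possibly a single vertex.

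As in [CPT26], **the paths of repelling pairs are vertex-disjoint**. Indeed, switching the two paths at a common vertex gives
$$d_H(t_1,t_3)+d_H(t_2,t_4)\le d_H(t_1,t_2)+d_H(t_3,t_4).$$
The four errors total less than $2$, so this contradicts repulsion.

A *route* between anchors $z$ and $z'$ is a connected subgraph of $H$ that contains both anchors and is contained in the union of all trunk paths and all paths of leashes containing $z$ or $z'$.

**Lemma 13.** Let $z_1,z_2,z_3,z_4$ be distinct anchors in cyclic order, in either direction. Every route between $z_1$ and $z_3$ shares a vertex with every route between $z_2$ and $z_4$.

*Proof.* Suppose two such routes are disjoint. Map the complete graph on $o,z_1,\dots,z_4$ into the drawing of $H$ as follows.

- The edge $oz_i$ follows the designated path of that spoke.
- The edge $z_iz_{i+1}$, with indices modulo $4$, follows the designated paths of the wheel edges on the rim arc between these two anchors that avoids the other two.
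- The diagonals $z_1z_3$ and $z_2z_4$ follow paths in the two routes.

Consider two vertex-disjoint edges of this $K_5$. If neither is a diagonal, their images are disjoint by (R1). If exactly one is a diagonal, the other is a spoke at an anchor not on that diagonal, and (R2) applies. The two diagonals have disjoint images by assumption. This contradicts (VKF). ∎

Let $P_1,\dots,P_m$ be the designated paths of the horizontal trunks, directed from west to east. Let $Q_1,\dots,Q_m$ be those of the vertical trunks, directed from south to north.

**Lemma 14.** Every $P_i$ meets every $Q_j$.

*Proof.* Extend $P_i$ by two leash paths to a route between $z_{\mathsf W}^-$ and $z_{\mathsf E}^-$. Extend $Q_j$ in the same way to a route between $z_{\mathsf S}^-$ and $z_{\mathsf N}^-$. The routes meet by Lemma 13. By (R3), they can meet only in $P_i\cap Q_j$. ∎

**Lemma 15.** For all $j$ and all $i<m$, the subpath $P_i\cap Q_j$ lies strictly before $P_{i+1}\cap Q_j$ on $Q_j$. The same holds with the roles of the two families exchanged.

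*Proof.* Write the two horizontal trunks as $\{w^{u-1},y\}$ and $\{w^u,y'\}$, and let $z^\pm$ be as in (R4). Put $Q=Q_j$. Let $\Lambda_{\mathsf S}$ and $\Lambda_{\mathsf N}$ be the leash paths joining the ends of $Q$ to $z_{\mathsf S}^-$ and $z_{\mathsf N}^-$.

Follow $P_i$ from its end $w^{u-1}$ until it first meets $Q$, at a vertex $v$. Let $R$ be this subpath together with the path of the leash $\{w^{u-1},z^-\}$. Define $v'$ and $R'$ in the same way from $P_{i+1}$, its end $w^u$, and the leash $\{w^u,z^+\}$.

By (R4), $P_i\cap P_{i+1}=\emptyset$ and $R\cap R'=\emptyset$. So $P_i\cap Q$ and $P_{i+1}\cap Q$ are disjoint subpaths of $Q$, and it suffices to show that $v$ precedes $v'$.

By (R3), the four graphs $R,R',\Lambda_{\mathsf S},\Lambda_{\mathsf N}$ are now pairwise disjoint, and
$$R\cap Q=\{v\},\qquad R'\cap Q=\{v'\}.$$
Moreover, $\Lambda_{\mathsf S}\cap Q$ is an initial subpath of $Q$, and $\Lambda_{\mathsf N}\cap Q$ is a final subpath. Neither contains $v$ or $v'$.

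Suppose $v'$ precedes $v$. Then
$$R\ \cup\ Q[v,\text{end}]\ \cup\ \Lambda_{\mathsf N}
\qquad\text{and}\qquad
R'\ \cup\ Q[\text{start},v']\ \cup\ \Lambda_{\mathsf S}$$
are disjoint. The first is a route between $z^-$ and $z_{\mathsf N}^-$. The second is a route between $z^+$ and $z_{\mathsf S}^-$. Whether $z^\pm$ belong to $\mathsf W$ or to $\mathsf E$, the anchors $z_{\mathsf S}^-,z^-,z^+,z_{\mathsf N}^-$ are in cyclic order. This contradicts Lemma 13.

The second statement follows from the reflection symmetry of $G$. ∎

*Proof of Proposition 12.* By Lemma 14, the $m^2$ sets $V(P_i)\cap V(Q_j)$ are nonempty. Suppose a vertex lies in the sets for both $(i,j)$ and $(i',j')$. Then it lies in $P_i\cap Q_j$ and in $P_{i'}\cap Q_j$. By Lemma 15, the subpaths $P_1\cap Q_j,\dots,P_m\cap Q_j$ occur in strictly increasing order along $Q_j$, so $i=i'$. Symmetrically, $j=j'$. Hence the $m^2=(M-1)^2$ sets are pairwise disjoint. ∎

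## 6. Proofs of the main theorems

*Proof of Theorems 1 and 2.* First let $f$ exceed a sufficiently large absolute constant, and let $k\ge f$. Choose
$$n=\lfloor f/10\rfloor,\qquad s=\lfloor k/(3n)\rfloor-1\ge2 .$$
The graph $G$ has at most $2k/3+9\le k$ terminals, covered by at most $2n+4\le f$ faces. Add pendant terminals at the hub, inside one of these faces, to reach exactly $k$.

We have $M=sL=\Theta(fk)$. All terminal distances are $O(fk)$ by Lemma 10. By Proposition 12, every planar graph that preserves them with error less than $\frac12$ has $\Omega(f^2k^2)$ vertices.

Taking $f=k$ proves Theorem 1, which is trivial for bounded $k$. We have also proved Theorem 2 except for bounded $f$. In that case it is the known result that some instances with all $k$ terminals on one face require exact planar emulators of size $\Omega(k^2)$ [CO20]. ∎

*Proof of Theorem 3.* Let $G_\kappa$ be the instance above with $f=k=\kappa$. Its terminal distances are at most $C\kappa^2$ for an absolute constant $C$. Put
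$$\kappa=\min\big\{k,\ \lfloor(3C\varepsilon)^{-1/2}\rfloor\big\}.$$
If $\kappa$ is below the constant needed for the construction, the claimed bound is $O(k)$ and holds trivially.

Otherwise, take $\lfloor k/\kappa\rfloor$ copies of $G_\kappa$. Join one vertex of each copy to a new common vertex by a path of length greater than $2C\kappa^2$. Add pendant terminals to reach $k$. The resulting graph is planar, and distances within each copy are unchanged.

Let $H$ be a planar emulator with distortion $1+\varepsilon$. On the terminals of one copy, its additive error is at most $\varepsilon C\kappa^2\le\frac13$. Proposition 12 gives $\Omega(\kappa^4)$ vertices of $H$, each within distance $2C\kappa^2$ of a terminal of that copy.

Terminals of different copies are more than $4C\kappa^2$ apart in $H$, so these vertex sets are disjoint. Therefore
$$|V(H)|=\Omega(k\kappa^3)=\Omega\big(\min\{k^4,\ k/\varepsilon^{3/2}\}\big).\qquad∎$$
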